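\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\title{Sharp higher integrability of projections for sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Hd}{\dim_{\mathrm{H}}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract} Let $t \in [1,2)$. Every planar Borel set of dimension greater than $t$ is shown to support a $t$-Frostman measure with almost all projections in $L^{3/(2-t)}$, and this exponent is sharp. For a prescribed measure, the threshold is $2/(2-t)$ by results of Peres--Schlag and Orponen. In particular, Marstrand's theorem holds with densities in $L^{3}$, and with no larger exponent. For $t \in (1,2)$ and projections to lines in $\R^{d}$, $d \geq 3$, the exponent $2/(2-t)$ is shown to be sharp even for sets. \end{abstract}

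\maketitle

\section{Introduction}

Measures in this paper are finite Borel measures. A measure $\mu$ is \emph{$t$-Frostman} if $\mu(B(x,r)) \lesssim r^{t}$ uniformly in $x$ and $r > 0$. We write $\pi_{\theta}$ for the orthogonal projection of the plane along $\theta \in S^{1}$.

By the theorem of Marstrand \cite{Mar}, in the form given by Kaufman \cite{Kau}, a Borel set $E \subset \R^{2}$ with $\Hd E > 1$ supports a probability measure with almost all projections in $L^{2}$. How much better than $L^{2}$ can one do when $\Hd E > t$? Peres and Schlag \cite{PS} observed that almost all projections of a compactly supported $t$-Frostman measure, $t \in (1,2)$, lie in $L^{p}$ for $p < 2/(2-t)$, and asked whether this range can be enlarged \cite[Section 9.2(ii)]{PS}. Orponen \cite{Orp} found, for each $p > 2/(2-t)$, a $t$-Frostman measure with no projection in $L^{p}$.

That example closes the problem for a prescribed measure. In projection theorems, however, one is usually given a set and is free to choose the measure. If the choice may depend on $\theta$, bounded densities are available for trivial reasons, so the problem is to find one measure for almost all directions. We show that this problem has a different answer.

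\begin{thm}\label{main} Let $t \in [1,2)$.
\begin{itemize}
\item[(a)] Every Borel set $E \subset \R^{2}$ with $\Hd E > t$ supports a $t$-Frostman probability measure $\nu$ such that
\[ \pi_{\theta}\nu \in L^{3/(2-t)} \quad \text{for almost every } \theta \in S^{1}. \]
\item[(b)] If $p > 3/(2-t)$, there is a compact set $E \subset [0,1]^{2}$ with $\Hd E > t$ such that every $t$-Frostman probability measure $\nu$ on $E$ satisfies $\pi_{\theta}\nu \notin L^{p}$ for almost every $\theta \in S^{1}$. When $t = 1$, this holds for every probability measure on $E$.
\end{itemize}
\end{thm}

Thus the best exponent in Marstrand's theorem is $3$. The gain is special to the plane. The argument of Peres and Schlag gives the exponent $2/(2-t)$ for the projections $\Pi_{e}(x) = x \cdot e$ in every dimension, and for $d \geq 3$ no choice of measure improves it:

\begin{thm}\label{high} Let $d \geq 3$, $t \in (1,2)$ and $p > 2/(2-t)$. There is a compact set $E \subset \R^{d}$ with $\Hd E > t$ such that, for every $t$-Frostman probability measure $\nu$ on $E$, the set $\{e \in S^{d-1} : \Pi_{e}\nu \notin L^{p}\}$ has positive measure. \end{thm}

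The measure in Theorem \ref{main}(a) is selected by a stronger form of Frostman's lemma. Say that $\nu$ is \emph{$t$-Frostman on rectangles in direction $\theta$}, with constant $C$, if
\begin{equation}\label{rect} \nu(R) \leq C|R|^{t/2} \end{equation}
for all rectangles $R$ with longer side parallel to $\theta$. Here $|R|$ is the area. Taking squares shows that such a measure is $t$-Frostman.

\begin{thm}\label{frostman} Let $t \in (0,2)$, and let $E \subset \R^{2}$ be a Borel set with $\Hd E > t$. Then some probability measure $\nu$ with compact support in $E$ is $t$-Frostman on rectangles in almost every direction, with a constant depending on the direction. \end{thm}

\begin{thm}\label{Lp} Let $t \in (1,2)$, and let $G \subset S^{1}$ be a Borel set. Assume that a compactly supported measure $\nu$ satisfies \eqref{rect} in all directions $\theta \in G$, with a common constant. Then
\[ \int_{G} \|\pi_{\theta}\nu\|_{L^{p}}^{2} \, d\mathcal{H}^{1}(\theta) < \infty, \qquad 1 \leq p < 3/(2-t). \] \end{thm}

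Theorem \ref{main}(a) follows by applying these two results with an exponent $t' \in (t,\Hd E)$, and with $G$ the closed set of directions where \eqref{rect} holds with constant $C = 1,2,\ldots$.

\begin{remark} If $\mu_{1},\mu_{2}$ are compactly supported $s$-Frostman measures on $\R$, $s \in (\tfrac12,1)$, then $\mu_{1} \times \mu_{2}$ satisfies \eqref{rect} with $t = 2s$ in all directions, by Fubini's theorem. So the convolution of $\mu_{1}$ with almost every dilate of $\mu_{2}$ lies in $L^{p}$ for $p < 3/(2-2s)$. The Sobolev embedding gives $p < 1/(1-s)$. \end{remark}

Section \ref{s2} contains a $\delta$-discretised form of Theorem \ref{Lp}, from which the theorem is deduced in Section \ref{s3}. Theorem \ref{frostman} is proved in Section \ref{s4}. The examples for Theorems \ref{main}(b) and \ref{high} are built in Sections \ref{s5} and \ref{s6}.

\subsection{Related work and open problems} For prescribed Frostman measures, norms of $\pi_{\theta}\mu$ integrated over directions were studied by D\k{a}browski, Orponen and Villa \cite{DOV}, by Liu \cite{Liu}, and by Li and Liu \cite{LL}. Recently Vergara \cite{Ver} and Yi \cite{Yi} showed that the endpoint $p = 2/(2-t)$ can fail in every direction, and Yi determined the full mixed-norm range. The counterexamples in \cite{Orp,Ver,Yi} each concern one particular measure.

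The deep input in our proof is the two-ends Furstenberg inequality of Wang and Wu \cite{WW}, which rests on the Furstenberg set theorem of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}. Demeter and O'Regan \cite{DO} used a discrete version of \eqref{rect}, the rectangular Katz--Tao condition, to remove the two-ends hypothesis by rescaling. Lemma \ref{cubes} is a weighted form of their argument. Lemma \ref{L2} is the usual high--low estimate, as in \cite{GSW}. The building block in Section \ref{s5} is a variant of Wolff's lattice Furstenberg set \cite{Wol}, and Section \ref{s6} uses the sticks of \cite{Orp}.

For $t > 1$, Theorem \ref{main}(b) leaves open whether measures of dimension smaller than $t$ on $E$ can always reach a higher exponent. Projections to $k$-planes with $k \geq 2$ are not treated here.

\subsection*{Notation} The family of half-open dyadic cubes of side $\delta$ which meet $A$ is $\cD_{\delta}(A)$, or simply $\cD_{\delta}$ when $A$ is the whole space. Lebesgue measure, cardinality and total mass are $|A|$, $\#A$ and $\|\nu\|$. Implicit constants may depend on fixed exponents such as $t,p,\epsilon,\eta$. We parametrise planar directions by slopes, and write $P_{a}(x,y) := y - ax$.

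\section{A $\delta$-discretised counterpart of Theorem \ref{Lp}}\label{s2}

Fix $t \in (1,2)$. A pair $(\nu,G)$ is \emph{admissible} if $\nu$ is a measure on the strip $[0,1) \times \R$, $G \subset [0,1)$, and
\begin{equation}\label{adm} \nu(\{(x,y) : x \in I, \ y - ax \in I'\}) \leq (|I||I'|)^{t/2}, \qquad a \in G, \end{equation}
for all intervals with $|I'| \leq |I|$. Put $T_{\delta}(a,b) := \{z \in [0,1) \times \R : |P_{a}z - b| \leq \delta\}$. The next proposition counts tubes in which $\nu$ is denser than in a wider concentric tube.

\begin{proposition}\label{mainProp} Let $(\nu,G)$ be admissible with $\|\nu\| \leq 1$. Let $\epsilon,\lambda > 0$, $H \geq 2$, and let $\delta$ be a sufficiently small dyadic number. Assume that $\cL \subset G \times \R$ has at most one point in each dyadic $\delta$-square, and that every $(a,b) \in \cL$ satisfies
\begin{equation}\label{heavy} \lambda \leq \nu(T_{\delta}(a,b)) \leq 2\lambda \quad \text{and} \quad \nu(T_{8H\delta}(a,b)) \leq H\lambda/\log^{2}(1/\delta). \end{equation}
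Then $\lambda^{3}\,\#\cL \lesssim H^{2}\delta^{t - \epsilon}$. \end{proposition}

\subsection{The inequality of Wang and Wu} Let $w \leq 1$ be dyadic.

\begin{definition} A finite set $P \subset [0,1)^{2}$ is a \emph{$(w,s)$-set} if each dyadic square of side $\rho \in [w,1]$ contains at most $(\rho/w)^{s}$ of its points. A family $\cJ \subset \cD_{w}([0,1))$ is a $(w,s)$-set if each dyadic interval of length $\rho \in [w,1]$ contains at most $(\rho/w)^{s}$ of its members. \end{definition}

For $J = [a_{J},a_{J} + w) \in \cD_{w}([0,1))$, let $\cT_{J}$ be the partition of the strip into the tubes $\{z : P_{a_{J}}z \in [b,b + w)\}$, $b \in w\Z$. The tube of $\cT_{J}$ containing $z$ is $T_{J}(z)$.

\begin{thm}[Wang--Wu]\label{WWthm} Let $\eta \in (0,1)$, and let $P \subset [0,1)^{2}$ be a $(w,t)$-set. For each $z \in P$, let $\cJ(z)$ be a $(w,2-t)$-set with $\#\cJ(z) \geq m$, such that each dyadic interval $K$ contains at most $|K|^{\eta}\,\#\cJ(z)$ of its members. Then
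\[ \#\{T_{J}(z) : z \in P, \, J \in \cJ(z)\} \gtrsim w^{\eta + t/2}m^{3/2}\,\#P. \] \end{thm}

This is \cite[Theorem 1.5 and Corollary 1.6]{WW} after point--line duality. The statement there concerns a Katz--Tao $(w,t)$-set of lines $\ell$, with shadings $Y(\ell)$ which are $(\epsilon_{1},\epsilon_{2})$-two-ends Katz--Tao $(w,2-t)$-sets of area at least $\Lambda w$. It reads
\[ \Big|\bigcup_{\ell} Y(\ell)\Big| \gtrsim w^{\epsilon + t\epsilon_{1}/2}\Lambda^{1/2}w^{(t-1)/2}\sum_{\ell} |Y(\ell)|. \]
Apply it to the lines $\{(a,P_{a}z) : a \in \R\}$, $z \in P$, shaded above the intervals in $\cJ(z)$, with $\Lambda \sim mw$, $\epsilon = \epsilon_{1} = \eta/2$ and $\epsilon_{2} = \eta\epsilon_{1}$.

\begin{lemma}\label{cubes} Let $(\nu,G)$ be admissible. Let $X_{J}$, $J \in \cD_{w}(G)$, be Borel sets such that $\{J : z \in X_{J}\}$ is a $(w,2-t)$-set for every $z$. Then, for $\epsilon > 0$,
\[ \sum_{J \in \cD_{w}(G)} \sum_{T \in \cT_{J}} \nu(X_{J} \cap T)^{3} \lesssim w^{t - \epsilon}\|\nu\|. \] \end{lemma}

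\begin{proof} By \eqref{adm}, always $\nu(X_{J} \cap T) \leq 2$. The terms with $\nu(X_{J} \cap T) \leq w^{2}$ contribute at most $w^{3}\|\nu\|$. So we may fix one of $O(\log(2/w))$ dyadic values $\lambda$, and consider the family $\cT$ of tubes with $\lambda \leq \nu(X_{J} \cap T) < 2\lambda$. Let $\eta > 0$ be small. It suffices to prove $\lambda^{3}\,\#\cT \lesssim w^{t - 8\eta}\|\nu\|$.

Put $\cJ_{0}(z) := \{J : z \in X_{J}, \, T_{J}(z) \in \cT\}$, so that $\int \#\cJ_{0} \, d\nu \geq \lambda\,\#\cT$. When $\cJ_{0}(z) \neq \emptyset$, let $K(z) \subset [0,1)$ be the first dyadic interval, in some fixed enumeration, which maximises
\[ |K|^{-\eta}\,\#\{J \in \cJ_{0}(z) : J \subset K\}. \]
Let $\cJ(z)$ consist of the members of $\cJ_{0}(z)$ inside $K(z)$. Then $\#\cJ(z) \geq w^{\eta}\,\#\cJ_{0}(z)$. By pigeonholing, there are dyadic numbers $u,m$ and a Borel set $Z$ on which $|K(z)| = u$ and $m \leq \#\cJ(z) < 2m$, such that
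\begin{equation}\label{mZ} m\,\nu(Z) \gtrsim w^{2\eta}\lambda\,\#\cT. \end{equation}

Partition $Z$ into the sets $Z_{\tau} := \{z \in Z \cap \tau : K(z) = K\}$, where $K \in \cD_{u}(G)$ and $\tau = \{P_{a_{K}}z \in [b,b + u)\} \in \cT_{K}$. The map
\[ \Phi(x,y) := (x,(y - a_{K}x - b)/u) \]
takes $\tau$ onto $[0,1)^{2}$. It takes the $w$-tubes with $J \subset K$ onto the corresponding $(w/u)$-tubes. Since $K$ meets $G$, condition \eqref{adm} gives
\begin{equation}\label{resc} \nu(\Phi^{-1}(Q)) \leq 2u^{t/2}\rho^{t}, \qquad Q \in \cD_{\rho}([0,1)^{2}). \end{equation}
Let $P \subset \Phi(Z_{\tau})$ be a maximal $(w/u,t)$-set. Every point of $\Phi(Z_{\tau})$ then lies in a dyadic square, of some side $\rho \in [w/u,1]$, containing at least $\tfrac12(\rho u/w)^{t}$ points of $P$. Summing \eqref{resc} over the maximal squares of this kind, we get $\nu(Z_{\tau}) \lesssim u^{t/2}(w/u)^{t}\,\#P$.

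By the choice of $K(z)$, the rescaled families $\cJ(z)$ satisfy the hypotheses of Theorem \ref{WWthm} at scale $w/u$. Hence
\[ \#\{T_{J}(z) : z \in Z_{\tau}, \, J \in \cJ(z)\} \gtrsim w^{\eta}(w/u)^{t/2}m^{3/2}\,\#P \gtrsim w^{\eta - t/2}m^{3/2}\nu(Z_{\tau}). \]
These tubes belong to $\cT$, and each arises from at most two tubes $\tau$. Summing over $\tau$ and using \eqref{mZ},
\[ \#\cT \gtrsim w^{\eta - t/2}m^{3/2}\nu(Z) \gtrsim w^{4\eta - t/2}(\lambda\,\#\cT)^{3/2}\|\nu\|^{-1/2}. \]
Squaring gives the required bound. \end{proof}

\subsection{An $L^{2}$ estimate} Fix a smooth $\varphi \geq 0$ with integral $1$, supported in $[-4,4]$ and positive on $[-3,3]$. Write $\varphi_{r}(b) := r^{-1}\varphi(b/r)$.

\begin{lemma}\label{L2} If $\omega$ is a measure on $\R^{2}$, $r \leq 1$ is dyadic and $H \geq 2$, then
\[ \int_{0}^{1} \|P_{a}\omega \ast (\varphi_{r} - \varphi_{Hr})\|_{L^{2}}^{2} \, da \lesssim Hr^{-1}\sum_{Q \in \cD_{r}} \omega(Q)^{2}. \] \end{lemma}

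\begin{proof} We have $\widehat{P_{a}\omega}(\xi) = \hat{\omega}(-a\xi,\xi)$ and $|\hat{\varphi}(r\xi) - \hat{\varphi}(Hr\xi)|^{2} \lesssim Hr|\xi|(1 + r|\xi|)^{-3}$. By Plancherel and the substitution $\zeta = (-a\xi,\xi)$, the left side is
\[ \lesssim Hr\int_{\R^{2}} |\hat{\omega}(\zeta)|^{2}(1 + r|\zeta|)^{-3} \, d\zeta. \]
For $R = 2^{j}/r$, $j \geq 0$, use the standard bound
\[ \int_{B(0,R)} |\hat{\omega}|^{2} \lesssim R^{2}(\omega \times \omega)(\{|z - z'| \leq 1/R\}) \lesssim R^{2}\sum_{Q \in \cD_{r}} \omega(Q)^{2}, \]
and sum over $j$. \end{proof}

\subsection{Proof of Proposition \ref{mainProp}} Write $N := \#\cL$ and $L := \log(1/\delta)$. For a dyadic interval $J \subset [0,1)$ with $|J| \geq \delta$, let
\[ n_{J}(z) := \#\{(a,b) \in \cL : a \in J, \, z \in T_{\delta}(a,b)\}. \]
Call $J$ \emph{popular for $z$} if $n_{J}(z) \geq (|J|/\delta)^{2-t}$. Let $X_{J}$ be the set of points for which $J$ is a maximal popular interval.

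If $(a,b) \in \cL$ and $z \in T_{\delta}(a,b)$, the dyadic $\delta$-interval containing $a$ is popular for $z$. Thus $z \in X_{J}$ for some $J \ni a$. By pigeonholing, there are a dyadic $w \in [\delta,1]$ and $\cL' \subset \cL$ with $\#\cL' \gtrsim N/L$ such that
\begin{equation}\label{pig} \nu(X_{J} \cap T_{\delta}(a,b)) \gtrsim \lambda/L, \qquad (a,b) \in \cL', \ a \in J \in \cD_{w}(G). \end{equation}
Put $r := \delta/w$. For $J \in \cD_{w}(G)$, partition the strip into the \emph{sticks}
\[ S = \{(x,y) : x \in I, \ y - a_{J}x \in [b,b + \delta)\}, \qquad I \in \cD_{r}([0,1)), \ b \in \delta\Z. \]
For $k = 1,2,3$, define $\Sigma_{k} := \sum_{J}\sum_{S} \nu(X_{J} \cap S)^{k}$. We estimate these three sums in turn.

First, $n_{J} \geq r^{t-2}$ on $X_{J}$, so
\begin{equation}\label{S1} \Sigma_{1} \leq r^{2-t}\sum_{J} \int n_{J} \, d\nu \leq 2r^{2-t}\lambda N. \end{equation}

Second, $\{J \in \cD_{w}(G) : z \in X_{J}\}$ is a $(w,2-t)$-set for every $z$. Indeed, a longer dyadic interval $K \subset [0,1)$ containing a member of this family is not popular, so it contains fewer than $(|K|/\delta)^{2-t}/(w/\delta)^{2-t}$ members. Fix $I = [x_{0},x_{0} + r) \in \cD_{r}([0,1))$. The map $(x,y) \mapsto ((x - x_{0})/r,y/r)$ takes $r^{-t}\nu|_{I \times \R}$ to a measure which is admissible with $G$. It takes the sticks over $I$ to the tubes in $\cT_{J}$, because $a_{J}x_{0} \in \delta\Z$. Applying Lemma \ref{cubes} and summing over $I$,
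\begin{equation}\label{S3} \Sigma_{3} \lesssim r^{2t}w^{t - \epsilon/2} \leq r^{t}\delta^{t - \epsilon/2}. \end{equation}

Third, fix $J$ and let $\omega$ be the image of $\nu|_{X_{J}}$ under $(x,y) \mapsto (x,(y - a_{J}x)/w)$. The sticks become dyadic $r$-squares. If $(a,b) \in \cL'$ and $a \in J$, the tube $T_{\delta}(a,b)$ becomes $T_{r}(\bar{a},\bar{b})$ with $(\bar{a},\bar{b}) = ((a - a_{J})/w,b/w)$. For every $(a',b')$ in the dyadic $r$-square containing $(\bar{a},\bar{b})$, \eqref{pig} and \eqref{heavy} give
\[ (P_{a'}\omega \ast \varphi_{r})(b') \gtrsim \frac{\lambda}{Lr} \quad \text{and} \quad (P_{a'}\omega \ast \varphi_{Hr})(b') \lesssim \frac{\lambda}{L^{2}r}. \]
For small $\delta$, the difference is $\gtrsim \lambda/(Lr)$. Different points of $\cL'$ give disjoint $r$-squares in $[0,1) \times \R$. Lemma \ref{L2}, summed over $J$, therefore yields
\begin{equation}\label{S2} \lambda^{2}N \lesssim L^{3}Hr^{-1}\Sigma_{2}. \end{equation}

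By Cauchy--Schwarz, $\Sigma_{2}^{2} \leq \Sigma_{1}\Sigma_{3}$. When we combine \eqref{S1}--\eqref{S2}, the powers of $r$ cancel:
\[ \lambda^{4}N^{2} \lesssim L^{6}H^{2}r^{-2} \cdot r^{2-t}\lambda N \cdot r^{t}\delta^{t - \epsilon/2} \lesssim H^{2}\delta^{t - \epsilon}\lambda N. \]
This proves the proposition. \qed

\section{Proof of Theorem \ref{Lp}}\label{s3}

Split $G$ into finitely many pieces, apply a similarity, and multiply $\nu$ by a constant. We may then assume that $G \subset [0,1)$ is a non-empty set of slopes, $(\nu,G)$ is admissible, $\spt \nu \subset [0,1)^{2}$ and $\|\nu\| \leq 1$. Put $p_{0} := 3/(2-t) > 3$. It is enough to treat $p \in (2,p_{0})$.

Fix a small $\eta > 0$, and define
\[ \mathfrak{M}(a,b) := \sup \{\delta^{\eta - 1}\nu(T_{\delta}(a,b)) : \delta \leq 1 \text{ dyadic}\}. \]
This function vanishes for $|b| > 2$. We claim that
\begin{equation}\label{maxest} \int_{G} \|\mathfrak{M}(a,\cdot)\|_{L^{p_{0}}}^{3} \, da < \infty. \end{equation}
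For every $a$ and almost every $b$, the supremum is attained, by the differentiation theorem for $P_{a}\nu$. For dyadic $\delta,\lambda$, let $\Omega_{\delta,\lambda}$ be the set of $(a,b) \in G \times \R$ where it is attained at $\delta$, and $\lambda \leq \nu(T_{\delta}(a,b)) < 2\lambda$. On the sets with $\lambda < \delta$ or $\delta > \delta_{0}(\eta)$, the function $\mathfrak{M}$ is bounded. So assume that $\delta$ is small and $\delta \leq \lambda \leq 1$.

Let $H \sim \delta^{-\eta}$ be a power of two. On $\Omega_{\delta,\lambda}$, maximality gives
\[ \nu(T_{8H\delta}(a,b)) \leq 2(8H)^{1 - \eta}\lambda \leq H\lambda/\log^{2}(1/\delta). \]
Proposition \ref{mainProp}, with $\epsilon = \eta/2$, shows that $N := \#\cD_{\delta}(\Omega_{\delta,\lambda})$ satisfies $\lambda^{3}N \lesssim \delta^{t - 5\eta/2}$. Let $M(a)$ be the number of these $N$ squares which meet $\{a\} \times \R$. Then $\int M = \delta N$. Also $M(a)^{3/p_{0}} \leq M(a)$, since $M(a)$ is an integer. Therefore
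\begin{align*} \int_{G} \|(\mathfrak{M}\mathbf{1}_{\Omega_{\delta,\lambda}})(a,\cdot)\|_{L^{p_{0}}}^{3} \, da & \lesssim (\delta^{\eta - 1}\lambda)^{3}\int (\delta M(a))^{3/p_{0}} \, da\\
& \leq \delta^{3\eta - t}\lambda^{3}N \lesssim \delta^{\eta/2}. \end{align*}
The cube roots of these bounds are summable over $(\delta,\lambda)$, which proves \eqref{maxest}.

Now put $f_{\delta}(a,b) := (P_{a}\nu \ast (\varphi_{\delta} - \varphi_{2\delta}))(b)$ for dyadic $\delta \leq 1/8$. Since $|f_{\delta}| \lesssim \delta^{-\eta}\mathfrak{M}$, we have $\|f_{\delta}\|_{L^{2}(G;L^{p_{0}})} \lesssim \delta^{-\eta}$. Since $\nu$ is $t$-Frostman, Lemma \ref{L2} gives $\|f_{\delta}\|_{L^{2}(G;L^{2})} \lesssim \delta^{(t-1)/2}$. Define $\beta \in (0,1)$ by $1/p = \beta/2 + (1 - \beta)/p_{0}$. By H\"older's inequality,
\[ \|f_{\delta}\|_{L^{2}(G;L^{p})} \lesssim \delta^{\beta(t-1)/2 - \eta}. \]
For $\eta < \beta(t-1)/2$ this is summable in $\delta$. The theorem follows from the expansion $P_{a}\nu = P_{a}\nu \ast \varphi_{1/4} + \sum_{\delta} f_{\delta}(a,\cdot)$. \qed

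\section{Proof of Theorem \ref{frostman}}\label{s4}

Fix $u \in (t,\Hd E)$ and $\epsilon := (u - t)/8$. Frostman's lemma gives a $u$-Frostman probability measure $\mu$ with compact support in $E$. After scaling, $\spt \mu$ has diameter at most $1/10$. In this section constants may depend on $\mu$, and directions are elements of $\R/\pi\Z$.

We first show that, at a given pair of scales, most points are responsible for a failure of \eqref{rect} in at most one short arc of directions. We then retain only those points whose arcs fall in a small set of directions. That set is chosen at random, so that the measure hardly changes at coarse scales.

\begin{lemma}\label{onedir} Let $0 < h \leq \rho \leq 1$, $\alpha := h^{\epsilon/2}$ and $\lambda := h^{-\epsilon}(\rho h)^{u/2}$. There are Borel sets $B \subset Y$ and a Borel map $\vartheta \colon Y \to \R/\pi\Z$ such that $\mu(B) \lesssim h^{\epsilon}$, and every $\rho \times h$ rectangle $R$ with direction $\theta$ satisfies
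\[ \mu\big(R \setminus (B \cup \{z \in Y : |\vartheta(z) - \theta| \leq \alpha\})\big) \leq 2\lambda. \] \end{lemma}

\begin{proof} Choose a maximal family of disjoint Borel sets $Y_{i}$ with $\mu(Y_{i}) \geq \lambda$, each contained in a $\rho \times h$ rectangle $R_{i}$. Let $Y := \bigcup Y_{i}$, and let $\vartheta$ be the direction of $R_{i}$ on $Y_{i}$. Next choose a maximal family of disjoint Borel sets $B_{j} \subset Y$ with $\mu(B_{j}) \geq \lambda$ and
\[ B_{j} \subset R_{j}' \cap \{|\vartheta - \theta_{j}'| > \alpha\}, \]
where $R_{j}'$ is a $\rho \times h$ rectangle with direction $\theta_{j}'$. Let $B := \bigcup B_{j}$. The inequality for $R$ follows from the maximality of the two families.

There are at most $1/\lambda$ sets $B_{j}$. Each meets $\lesssim \rho^{u}/\lambda$ sets $Y_{i}$, because those lie in a common disc of radius $O(\rho)$. If $Y_{i}$ meets $B_{j}$, the angle between $R_{i}$ and $R_{j}'$ exceeds $\alpha$, so $R_{i} \cap R_{j}'$ has diameter $\lesssim h/\alpha$. Hence $\mu(B) \lesssim \lambda^{-2}\rho^{u}(h/\alpha)^{u} \leq h^{\epsilon}$. \end{proof}

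\subsection{The random selection} Let $s_{0} := 1$ and $s_{i} := 2^{-(1 + \epsilon)^{i}}$ for $i \geq 1$. List the pairs $(s_{j},s_{i})$, with $i \geq 1$ and $0 \leq j \leq i$, as $(\rho_{n},h_{n})_{n \geq 1}$ in order of increasing $i$. Let $\alpha_{n},\lambda_{n}$ be as in Lemma \ref{onedir}, and put
\[ \ell_{n} := \alpha_{n}^{1/100}, \qquad \Lambda_{n} := (n!)^{2}. \]
Since $\log(1/h_{n}) \gtrsim \exp(c\sqrt{n})$, we have $\Lambda_{n} = \ell_{n}^{-o(1)}$ and $\sum \ell_{n} < \infty$.

Fix a large $n_{0}$ and set $\mu_{n_{0}} := \mu$. For $n > n_{0}$ we construct measures $\mu_{n} = W_{n}\mu_{n-1}$, with $0 \leq W_{n} \leq n^{2}$, and sets of directions $A_{n}$, such that:
\begin{itemize}
\item[(i)] $|A_{n}| \lesssim n^{-2}$;
\item[(ii)] $\mu(R \cap \{W_{n} \neq 0\}) \leq 2\lambda_{n}$ for all $\rho_{n} \times h_{n}$ rectangles $R$ with direction outside $A_{n}$;
\item[(iii)] $|\mu_{n}(V) - \mu_{n-1}(V)| \leq \ell_{n}^{3}$ whenever $V$ is a union of dyadic squares of side at least $\ell_{n}$.
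\end{itemize}
In particular, $\mu_{n} \leq \Lambda_{n}\mu$.

Apply Lemma \ref{onedir} to $\mu$ and $(\rho_{n},h_{n})$. Partition $\R/\pi\Z$ into arcs $I$ of length $\sim \alpha_{n}$, and let $Y_{I} := \{z \in Y \setminus B : \vartheta(z) \in I\}$. Call $I$ \emph{heavy} if $\mu(Y_{I}) \geq \alpha_{n}^{1/2}$, and \emph{light} otherwise. Select each light arc independently with probability $n^{-2}$, and let $\xi_{I} \in \{0,1\}$ record the outcome. Define
\[ W_{n} := 0 \text{ on } B, \qquad W_{n} := n^{2}\xi_{I} \text{ on } Y_{I} \text{ for light } I, \qquad W_{n} := 1 \text{ elsewhere}. \]
Let $A_{n}$ be the closed $\alpha_{n}$-neighbourhood of the union of the heavy and the selected arcs. Then (ii) follows from Lemma \ref{onedir}. There are at most $\alpha_{n}^{-1/2}$ heavy arcs, so $\E|A_{n}| \lesssim \alpha_{n}^{1/2} + n^{-2} \lesssim n^{-2}$.

For a dyadic square $Q$ with side in $[\ell_{n},2\ell_{n})$,
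\[ \mu_{n}(Q) - \mu_{n-1}(Q) = -\mu_{n-1}(Q \cap B) + \sum_{I \text{ light}} (n^{2}\xi_{I} - 1)\mu_{n-1}(Q \cap Y_{I}). \]
The last sum has mean zero and variance at most $\Lambda_{n}^{2}\alpha_{n}^{1/2}$. Consequently
\[ \E\sum_{Q} |\mu_{n}(Q) - \mu_{n-1}(Q)| \lesssim \Lambda_{n}(h_{n}^{\epsilon} + \ell_{n}^{-2}\alpha_{n}^{1/4}) \lesssim \ell_{n}^{4}. \]
By Markov's inequality, (i) and (iii) hold simultaneously with positive probability if $n_{0}$ is large. We fix such an outcome.

\subsection{The limit measure} By (iii), $\tfrac12 \leq \|\mu_{n}\| \leq 2$ if $n_{0}$ is large. Let $\nu$ be a weak limit of a subsequence. It is non-zero, and $\spt \nu \subset \spt \mu$. By (i), almost every direction $\theta$ lies in only finitely many sets $A_{n}$. Fix such a $\theta$, and an $a \times b$ rectangle $R$ with direction $\theta$, where $b \leq a$. In proving \eqref{rect}, we may assume that $a \leq 1/10$ and that $b$ is small in terms of $\theta$.

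Let $V$ be the union of the dyadic squares with side in $[b,2b)$ which meet the open $b$-neighbourhood of $R$. Let $\rho_{n}$ and $h_{n}$ be the smallest terms of $(s_{i})$ which are at least $10a$ and $10b$, respectively. Then $V$ lies in a $\rho_{n} \times h_{n}$ rectangle with direction $\theta$, and $\theta \notin A_{n}$. Moreover $\rho_{n} \lesssim a^{1 - \epsilon}$ and $b \leq h_{n} \lesssim b^{1 - \epsilon}$, so $\lambda_{n} \lesssim b^{-3\epsilon}(ab)^{u/2}$.

Let $m$ be the last index with $\ell_{m} > b$. Then $m \geq n$ and $\Lambda_{m} \lesssim \ell_{m}^{-\epsilon} \leq b^{-\epsilon}$. The measure $\mu_{m}$ vanishes on $\{W_{n} = 0\}$, so (ii) gives $\mu_{m}(V) \leq 2\Lambda_{m}\lambda_{n}$. Since $R$ lies in the interior of $V$, property (iii) now yields
\[ \nu(R) \leq \mu_{m}(V) + \sum_{k > m} \ell_{k}^{3} \lesssim b^{-4\epsilon}(ab)^{u/2} + b^{2} \lesssim (ab)^{t/2}. \]
Normalising $\nu$ completes the proof. \qed

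\section{Proof of Theorem \ref{main}(b)}\label{s5}

We may assume $p < \infty$. Choose $\epsilon > 0$ so small that $v := t + \epsilon/2$ satisfies
\begin{equation}\label{param} (2 - v)/3 - 1/p > 6\epsilon. \end{equation}

\begin{proposition}\label{block} For every $\gamma > 0$ there are a dyadic $\Delta \leq \gamma$ and a family $\cP$ of closed dyadic $\Delta$-squares in $[0,1]^{2}$ with the following properties.
\begin{itemize}
\item[(i)] The uniform probability on $\cup\cP$ is $v$-Frostman, with constant independent of $\gamma$.
\item[(ii)] For every Borel set $G \subset [-1,1]$ with $|G| > 0$, there is $\mathcal{B} \subset \cP$ such that $\Delta^{t}\,\#\mathcal{B} \leq \gamma/|G|$, and every measure $\nu$ satisfies
\[ \nu(\cup(\cP \setminus \mathcal{B})) \leq \gamma\sup_{s \in G} \|P_{s}\nu\|_{L^{p}}. \]
\end{itemize} \end{proposition}

The family $\cP$ will consist of many small affine copies of one lattice configuration. The copies are chosen at random, so that for any set $G$, almost all points lie on many rich lines with slopes near $G$.

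\subsection{The lattice configuration} Let $A,B$ be large powers of two with $A \sim B^{(2v-1)/(2-v)}$, and put $\delta := 1/(AB^{2})$. Then $B \sim \delta^{-(2-v)/3}$ and $A^{2}B \sim \delta^{-v}$. With $q_{i} := Bi - 1$, define
\[ P := \{(AB/q_{i},\,j/q_{i}) : A < i \leq 2A, \ 0 \leq j < AB\} \subset [0,1]^{2}. \]
Thus $\#P \sim \delta^{-v}$. The columns of $P$ are $\gtrsim 1/A$ apart, and the points in a column are $\gtrsim 1/(AB)$ apart. Hence
\begin{equation}\label{KT} \#(P \cap B(z,r)) \lesssim (1 + Ar)(1 + ABr) \lesssim (r/\delta)^{v}, \qquad \delta \leq r \leq 1. \end{equation}
Join each $z \in P$ to the $m := 6B + 1$ points $(0,n/B)$, $|n| \leq 3B$, and let $\Theta(z)$ be the set of slopes of these lines. For the point with indices $(i,j)$, the slopes are $\delta(Bj - nq_{i})$. This shows the following.
\begin{itemize}
\item[(L1)] $\Theta(z) \subset \delta\Z$ is an arithmetic progression with gap in $[1/B,2/B]$, and its convex hull contains $[-2,3]$.
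\item[(L2)] For each $a \in \delta\Z$, the points $z$ with $a \in \Theta(z)$ lie on at most $7$ lines of slope $a$, because $n \equiv a/\delta \pmod B$. There are at most $7A \lesssim \delta m\,\#P$ such points.
\end{itemize}

\subsection{Random copies} Let $k \sim \delta^{-\epsilon}$ be a power of two, $N := k^{2}$ and $\rho := k^{-4}$. By \eqref{param}, $B \geq k^{5}$ for small $\delta$. Let $V$ be the real subspace of $L^{2}(\R)$ of functions which vanish outside $[-1,1)$ and are constant on dyadic $\delta$-intervals. Let $V_{0} \subset V$ consist of those with mean zero on every dyadic $\rho$-interval.

Choose $(\sigma,\phi) \in [1,2] \times [0,1]$ uniformly at random. The linear map $L_{g}(x,y) := (x,\sigma y + \phi x)$ changes a slope $a$ into $g(a) := \sigma a + \phi$. Equip $P$ with its uniform probability, and define $U_{g} \colon V \to L^{2}(P)$ by
\[ U_{g}f(z) := \frac{1}{m}\sum_{a \in \Theta(z)} f(g(a)). \]
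By Cauchy--Schwarz and (L2), $\|U_{g}f\|^{2} \lesssim \delta\sum_{a \in \delta\Z} f(g(a))^{2} \leq \|f\|_{2}^{2}$ for every $g$.

On $V_{0}$ these operators are much smaller on average. If $f \in V_{0}$, the integral of $f$ over any interval has modulus at most $2\rho^{1/2}\|f\|_{2}$. For $a \neq a'$, the substitution $s = g(a)$ gives, with suitable intervals $I_{s} \subset [1,2]$,
\[ |\E f(g(a))f(g(a'))| = \Big|\int f(s)\int_{I_{s}} f(s + \sigma(a' - a)) \, d\sigma \, ds\Big| \lesssim \frac{\rho^{1/2}\|f\|_{2}^{2}}{|a - a'|}. \]
Also $\E f(g(a))^{2} \leq \|f\|_{2}^{2}$. Summing over $a,a' \in \Theta(z)$ and using (L1),
\[ \E\|U_{g}f\|^{2} \lesssim (B^{-1} + \rho^{1/2}\log B)\|f\|_{2}^{2} \lesssim N^{-1}\log(1/\delta)\|f\|_{2}^{2}, \qquad f \in V_{0}. \]
We now use the matrix Chernoff inequality \cite[Theorem 5.1.1]{Tro}: if $X_{i}$ are independent positive semidefinite $n \times n$ matrices with $\|X_{i}\| \leq K$, then $\E\|\sum X_{i}\| \leq 2\|\sum \E X_{i}\| + K\log n$. Apply it to $N$ independent copies of the quadratic form $\|U_{g}f\|^{2}$ on $V_{0}$, whose dimension is at most $2/\delta$. We obtain maps $g_{1},\ldots,g_{N}$ such that
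\begin{equation}\label{frame} \sum_{i = 1}^{N} \|U_{g_{i}}f\|^{2} \lesssim \log(1/\delta)\|f\|_{2}^{2} \quad \text{for all } f \in V_{0}. \end{equation}

\begin{proof}[Proof of Proposition \ref{block}] Let $h_{1},\ldots,h_{N}$ be the homotheties taking $[0,4)^{2}$ onto the squares in $\cD_{1/k}([0,1)^{2})$. Put $\Delta := \delta/k$. Let $Q(i,z)$ be the closure of the dyadic $\Delta$-square containing $h_{i}L_{g_{i}}z$, and let $\cP := \{Q(i,z) : 1 \leq i \leq N, \, z \in P\}$. These squares are distinct for small $\delta$, since $P$ is $\gtrsim B\delta$ separated.

Each square has mass $\sim k^{-2}\delta^{v}$ under the uniform probability. By \eqref{KT}, a disc of radius $r$ has mass $\lesssim \delta^{v-2}r^{2}$ if $r \leq \Delta$, mass $\lesssim k^{-2}(kr)^{v}$ if $\Delta \leq r \leq 1/k$, and mass $\lesssim r^{2}$ if $r \geq 1/k$. This proves (i).

For (ii), let $f$ and $f_{0}$ be the averages of $\mathbf{1}_{G}$ over dyadic intervals of lengths $\delta$ and $\rho$, respectively. Then $f - f_{0} \in V_{0}$ and $\|f - f_{0}\|_{2}^{2} \leq |G|$. By (L1), every dyadic $\rho$-interval in $[-1,1)$ contains $\gtrsim \rho m$ points of $g_{i}(\Theta(z))$. Hence $U_{g_{i}}f_{0} \geq 2c|G|$ everywhere, for an absolute $c > 0$. Define
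\[ \mathcal{B} := \{Q(i,z) : U_{g_{i}}f(z) < c|G|\}. \]
By \eqref{frame} and Chebyshev's inequality, $\#\mathcal{B} \lesssim |G|^{-1}\log(1/\delta)\,\#P$. So
\[ \Delta^{t}\,\#\mathcal{B} \lesssim |G|^{-1}\log(1/\delta)\delta^{t - v + \epsilon t} \leq |G|^{-1}\log(1/\delta)\delta^{\epsilon/2}. \]

For $s \in G$, let $H_{s}$ be the union of the intervals $P_{s}(Q(i,z))$ over all $(i,z)$ such that $g_{i}(\Theta(z))$ meets the dyadic $\delta$-interval containing $s$. By (L2), for each $i$ the relevant squares meet one of at most $7$ segments of length $O(1/k)$, with slope within $\delta$ of $s$. Thus $|H_{s}| \lesssim N\Delta = k\delta$. On the other hand, if $\zeta \in Q(i,z)$ and $Q(i,z) \notin \mathcal{B}$, then
\[ |\{s \in G : P_{s}\zeta \in H_{s}\}| \geq \delta m\,U_{g_{i}}f(z) \gtrsim \delta B|G|. \]
By Fubini's theorem and H\"older's inequality,
\[ \delta B|G|\,\nu(\cup(\cP \setminus \mathcal{B})) \lesssim \int_{G} (P_{s}\nu)(H_{s}) \, ds \lesssim |G|(k\delta)^{1 - 1/p}\sup_{s \in G} \|P_{s}\nu\|_{L^{p}}. \]
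Finally, $k\delta^{-1/p}/B \lesssim \delta^{5\epsilon}$ by \eqref{param}. Both assertions in (ii) follow once $\delta$ is small enough in terms of $\gamma$. \end{proof}

\subsection{The Cantor set}\label{cantor} Start with $E_{0} := [0,1]^{2}$ and $\Delta_{0} := 1$. Given a union $E_{n-1}$ of $\Delta_{n-1}$-squares, apply Proposition \ref{block} with $\gamma = 2^{-n}\Delta_{n-1}^{2}$. If $n$ is odd, reflect the resulting family in the diagonal. Place a homothetic copy of this family in each square of $E_{n-1}$, obtaining a union $E_{n}$ of $\Delta_{n}$-squares. Let $E := \bigcap E_{n}$.

Dividing mass equally at each step gives a probability measure on $E$. By (i), discs of radius $r \in [\Delta_{n},\Delta_{n-1})$ have mass at most $C^{n}r^{v}$. Since $\Delta_{n} \leq 2^{-n}\Delta_{n-1}$, we have $C^{n} = r^{-o(1)}$. Hence $\Hd E \geq v > t$.

Suppose that a probability measure $\nu$ on $E$ has projections in $L^{p}$ for a set of directions of positive measure. After possibly exchanging the coordinates, there are $M < \infty$ and a compact set $G \subset [-1,1]$ with $|G| > 0$, such that $\|P_{s}\nu\|_{L^{p}} \leq M$ for $s \in G$. Let $n$ be odd if the coordinates were exchanged, and even otherwise.

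Restricting $\nu$ to a square of $E_{n-1}$ and enlarging that square to unit size does not increase the norms of the projections. Apply (ii) in each of the at most $\Delta_{n-1}^{-2}$ squares of $E_{n-1}$. We find a union $F_{n}$ of at most $2^{-n}|G|^{-1}\Delta_{n}^{-t}$ squares of side $\Delta_{n}$ such that $\nu(E \setminus F_{n}) \leq 2^{-n}M$.

If $\nu$ is $t$-Frostman, then also $\nu(F_{n}) \to 0$, contradicting $\|\nu\| = 1$. If $t = 1$ and $\nu$ is arbitrary, fix $s \in G$. Then $\nu(F_{n}) \leq M|P_{s}(F_{n})|^{1 - 1/p} \to 0$, and we reach the same contradiction. \qed

\section{Proof of Theorem \ref{high}}\label{s6}

We may assume $p < \infty$. It suffices to treat $d = 3$, since the example can then be embedded in $\R^{d}$. We use the projections
\[ P_{s}(x) := x_{3} - s_{1}x_{1} - s_{2}x_{2}, \qquad s \in \Omega := [-2,2] \times [0,1]. \]
The set will be made of sticks whose directions are determined by their positions. Fix $\epsilon > 0$, small in terms of $t$ and $p$, and put $v := t + \epsilon$.

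\subsection{Arrangement of sticks} Start with the cube $[0,1]^{3}$ and $\Delta_{0} := 1$. Suppose that the cubes of generation $n - 1$, of side $\Delta := \Delta_{n-1}$, have been chosen. Take a dyadic $\delta = \delta_{n}$ which is sufficiently small and satisfies $\delta \leq (2^{-n}\Delta)^{n}$. Define
\[ D := \delta^{-t/2 + \epsilon}, \qquad r := D\delta, \qquad w := \delta^{v - 1}, \qquad \Delta_{n} := \delta\Delta. \]
In each cube of generation $n - 1$, consider the points $c = (c_{1},c_{2},c_{3})$ whose coordinates relative to that cube are $(4ir,jw,\tfrac12) \in [\tfrac14,\tfrac34]^{3}$, with $i,j \in \Z$. The \emph{stick} $S_{c}$ is the union of the closed dyadic $\Delta_{n}$-cubes meeting the segment
\[ \{c + \tau(1,c_{1},c_{2}) : |\tau| \leq r\Delta\}. \]
These cubes form generation $n$. Let $E$ be the intersection of all generations.

Each stick has $\sim D$ cubes. Within one parent, sticks with the same $i$ have parallel horizontal projections, at mutual distances $\gtrsim w\Delta \gg \Delta_{n}$. So the sticks are disjoint, and each parent has $\sim D/(rw) = \delta^{-v}$ children. Call a set $Q \times \R$, with $Q \subset \R^{2}$ a square of side $\rho$, a \emph{$\rho$-column}. For $\delta \leq \rho \leq 1$, the number of children of a given parent which meet a $\rho\Delta$-column is
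\begin{equation}\label{column} \lesssim (\rho/\delta)(1 + \rho/w) \lesssim (\rho/\delta)^{v}. \end{equation}
As in Section \ref{cantor}, it follows that $\Hd E \geq v > t$.

\subsection{The distribution of directions} Let $\nu$ be a $t$-Frostman probability measure on $E$. Constants may now depend on $\nu$, but not on $n$. We first claim that every $\rho$-column has measure $\lesssim \rho^{1 + \epsilon}$.

Let $\Delta_{n} \leq \rho < \Delta_{n-1}$. By \eqref{column} and induction, the column meets at most $C^{n} = \rho^{-o(1)}$ cubes of generation $n - 1$. If $\rho \geq r\Delta$, each contributes $\lesssim \rho^{t}$, since its children lie within $O(r\Delta)$ of a horizontal plane. If $\rho < r\Delta$, then $\rho \leq \Delta_{n}^{1 - t/2}$, and by \eqref{column} each contributes
\[ \lesssim (\rho/\Delta_{n})^{v}\Delta_{n}^{t} \leq \rho^{v - 2\epsilon/(2-t)}. \]
Since $t > 1$, the claim follows for small $\epsilon$.

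Let $\omega_{n}$ be the probability measure on $[0,1]^{2}$ which places the mass $\nu(S_{c})$ at $(c_{1},c_{2})$ for each stick of generation $n$. Then
\begin{equation}\label{omega} \omega_{n}(B(x,\rho)) \lesssim \rho^{1 + \epsilon}, \qquad \rho \geq 1/D. \end{equation}
For $\rho \geq r\Delta$ this follows from the claim. For $1/D \leq \rho < r\Delta$, the disc contains the points $(c_{1},c_{2})$ of $\lesssim \Delta^{-4}(1 + \rho/w)$ sticks, each of mass $\lesssim D\delta^{t} = \delta^{2\epsilon}/D$. Their total mass is
\[ \lesssim \Delta^{-4}\rho(\delta^{2\epsilon} + \delta^{1 - t/2}) \lesssim \rho\delta^{\epsilon} \leq \rho^{1 + \epsilon}. \]

\subsection{Projections of the sticks} Say that $S_{c}$ is \emph{aligned with $s$} if
\[ |c_{2} - s_{1} - s_{2}c_{1}| \leq 1/D. \]
In this case $|P_{s}(S_{c})| \lesssim \delta$. For each stick, the aligned parameters form a strip in $\Omega$ of area $2/D$. The strips associated with $x = (c_{1},c_{2})$ and $x' = (c_{1}',c_{2}')$ intersect in area $\lesssim D^{-2}/(|x - x'| + 1/D)$.

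Let $F_{n}(s)$ be $D$ times the total mass of the sticks of generation $n$ aligned with $s$. Then $\int_{\Omega} F_{n} = 2$, and by \eqref{omega},
\[ \int_{\Omega} F_{n}^{2} \lesssim \iint \frac{d\omega_{n}(x) \, d\omega_{n}(x')}{|x - x'| + 1/D} \lesssim 1. \]
Assume that $P_{s}\nu \in L^{p}$ for almost every $s \in \Omega$. For large $M$, the complement in $\Omega$ of $G := \{s \in \Omega : \|P_{s}\nu\|_{L^{p}} \leq M\}$ is so small that Cauchy--Schwarz gives $\int_{G} F_{n} \geq 1$ for all $n$.

Let $H_{s}$ be the union of the sets $P_{s}(S_{c})$ over the sticks aligned with $s$. There are $\lesssim \Delta^{-3}\delta^{-v}/D$ sticks in all, so
\[ \int_{\Omega} |H_{s}| \, ds \lesssim \Delta^{-3}\delta^{1 - v}D^{-2} = \Delta^{-3}\delta^{1 - 3\epsilon}. \]
Since $F_{n}(s) \leq D\,(P_{s}\nu)(H_{s})$, two applications of H\"older's inequality give
\[ 1 \leq \int_{G} F_{n} \lesssim M\Delta^{-3}\delta^{-t/2 + \epsilon + (1 - 3\epsilon)(1 - 1/p)}. \]
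The hypothesis $p > 2/(2-t)$ means that $1 - 1/p > t/2$, so the exponent of $\delta$ is positive for small $\epsilon$. The right side then tends to zero as $n \to \infty$. This contradiction proves Theorem \ref{high}. \qed

\begin{thebibliography}{99}

\bibitem{DOV} D. D\k{a}browski, T. Orponen and M. Villa. Integrability of orthogonal projections, and applications to Furstenberg sets. \emph{Adv. Math.} 407 (2022), 108567.

\bibitem{DO} C. Demeter and W. O'Regan. Incidence estimates for quasi-product sets and applications. arXiv:2511.15899.

\bibitem{GSW} L. Guth, N. Solomon and H. Wang. Incidence estimates for well spaced tubes. \emph{Geom. Funct. Anal.} 29 (2019), 1844--1863.

\bibitem{Kau} R. Kaufman. On Hausdorff dimension of projections. \emph{Mathematika} 15 (1968), 153--155.

\bibitem{LL} L. Li and B. Liu. Preprint, arXiv:2403.15784.

\bibitem{Liu} B. Liu. Mixed-norm of orthogonal projections and analytic interpolation on dimensions of measures. \emph{Rev. Mat. Iberoam.} 40 (2024), 827--858.

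\bibitem{Mar} J. M. Marstrand. Some fundamental geometrical properties of plane sets of fractional dimensions. \emph{Proc. London Math. Soc.} (3) 4 (1954), 257--302.

\bibitem{Orp} T. Orponen. A note on higher integrability of projections. \emph{Bull. Lond. Math. Soc.} 57 (2025), 3699--3708.

\bibitem{OS} T. Orponen and P. Shmerkin. Projections, Furstenberg sets, and the $ABC$ sum-product problem. arXiv:2301.10199.

\bibitem{PS} Y. Peres and W. Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.} 102 (2000), 193--251.

\bibitem{RW} K. Ren and H. Wang. Furstenberg sets estimate in the plane. arXiv:2308.08819.

\bibitem{Tro} J. A. Tropp. An introduction to matrix concentration inequalities. \emph{Found. Trends Mach. Learn.} 8 (2015), 1--230.

\bibitem{Ver} V. Vergara. Failure of endpoint integrability for orthogonal projections of Frostman measures. arXiv:2611.39102.

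\bibitem{WW} H. Wang and S. Wu. Two-ends Furstenberg estimates in the plane. arXiv:2509.21869.

\bibitem{Wol} T. Wolff. Recent work connected with the Kakeya problem. In \emph{Prospects in Mathematics}, Amer. Math. Soc., 1999, 129--162.

\bibitem{Yi} G. Yi. Sharp finite mixed-norm ranges of orthogonal line projections in $\R^{2}$. arXiv:2612.02699.

\end{thebibliography}

\end{document}
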